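\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{property}{Property}
\newenvironment{proof}{\noindent Proof:}{\hfill$\square$\medskip}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\cL{\mathcal{L}}

\begin{document}

\title{\Large Decomposing Voronoi Diagrams and Arrangements:\\ Tight Bounds, Algorithms and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Algorithms handle a curved Voronoi diagram by cutting its regions into cells of constant description complexity. The standard tool is the vertical decomposition. For $n$ algebraic surfaces in $\R^d$, $d\ge4$, it has $O(n^{2d-4+\eps})$ cells, and its size has long been conjectured to be close to $n^d$. We disprove this conjecture for every $d\ge 5$: there are $n$ quadrics whose vertical decomposition has $\Omega(n^{2d-4})$ cells in every coordinate system. The same size can be reached inside one region of a Bregman Voronoi diagram with site-dependent generators. We then show that other decompositions do have the conjectured size. Every arrangement can be cut into $O(n^{d+\eps})$ cells. The Voronoi diagram of $n$ polynomial distance functions in general position with $B$-bit coefficients can be cut, within a cube, into $O(n^{d+\eps}B^{c})$ cells, in the same expected time, and exact nearest neighbor queries then take $O(B)$ time. The exponent $d$ is optimal, and was previously attained only for $d\le3$. The proof rests on a packing bound for a logarithmic metric on the region below a lower envelope.
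\end{abstract}

{\bf Categories and Subject Descriptors}: F.2.2 [{\bf Analysis of Algorithms and Problem Complexity}]: Geometrical problems and computations; G.2.1 [{\bf Discrete Mathematics}]: Combinatorics.

{\bf General Terms:} Algorithms, Theory

\section{Introduction and prior work}

Attach a distance function $f_i$ on $\R^d$ to each of $n$ sites. The {\em Voronoi diagram} of the sites is the {\em minimization diagram} of these functions: the region of site $i$ is
$$\{x \mid f_i(x)\le f_j(x)\ \ \forall j\}.$$
Nielsen, Boissonnat and Nock~\cite{NBN} studied the case where the $f_i$ are Bregman divergences. When all sites share one generator, their first-type diagram is affine, and the theory of convex polytopes applies. When each site mixes $k$ generators in its own proportions, they obtain the curved {\em $k$-bag} diagrams, which include the anisotropic diagrams of Labelle and Shewchuk~\cite{LS}. They treat these by linearization, with an exponent of about $(k+d)/2$, and they close their paper by asking for efficient data structures in higher dimensions.

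The size of a curved diagram is well understood. Halperin and Sharir~\cite{HS,Sharir} proved that it is $O(n^{d+\eps})$ for algebraic functions of bounded degree, whatever $k$ is. Its vertices, edges and $2$-faces can be computed within the same bound~\cite{AAS}. The difficulty is to search it. A region may have many faces and a complicated topology, and the usual techniques of point location and random sampling first require it to be cut into pieces of constant description complexity. This is the {\em decomposition problem}.

The general-purpose solution is the {\em vertical decomposition} of Chazelle, Edelsbrunner, Guibas and Sharir~\cite{CEGS}. For an arrangement of $n$ surfaces in $\R^d$, they bounded its size by roughly $n^{2d-3}$. Koltun~\cite{Koltun} improved this to $O(n^{2d-4+\eps})$ for $d\ge4$. To the best of our knowledge, the only lower bound has been the size $\Omega(n^d)$ of the arrangement itself. The conjecture that $n^d$ is nearly the truth is one of the central open questions on arrangements~\cite{AS,Koltun}.

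For minimization diagrams, point location with $O(n^{d+\eps})$ storage is known for $d\le3$~\cite{AAS}, and so is a decomposition of that size~\cite{AES}. For $d\ge4$, one can use the polynomial partitions of Agarwal, Aronov, Ezra and Zahl~\cite{AAEZ}. These apply to the whole arrangement of the graphs in $\R^{d+1}$, and use $O(n^{d+1+\eps})$ storage.

This paper makes three contributions.

\begin{itemize}
\item The conjecture on vertical decompositions is false for all $d\ge5$, and Koltun's exponent $2d-4$ is {\em exact} (Theorem~\ref{th-lower}). The counterexample consists of quadrics, is stable under perturbation, and defeats all coordinate systems at once. In a given coordinate system, one region of an anisotropic Voronoi diagram already has that many cells (Theorem~\ref{th-aniso}).

\item Every arrangement nevertheless has a decomposition into $O(n^{d+\eps})$ cells of constant description complexity (Theorem~\ref{th-arr}). This is a short step from the hierarchical partition of~\cite{AAEZ}. It gives cuttings of nearly optimal size in all dimensions.

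\item Voronoi diagrams with $B$-bit data have decompositions of size $O(n^{d+\eps}B^c)$ in every fixed dimension, with a matching construction time and $O(B)$ query time (Theorem~\ref{th-vor}). This is the main technical result. It is optimal up to a factor $n^\eps$ whenever $B=n^{o(1)}$. We have not been able to remove the dependence on $B$.
\end{itemize}

Several ideas come from elsewhere. The lower bound iterates a folding map, in the spirit of the deformed products used against the simplex method~\cite{AZ}. The neighborhoods of Section~\ref{sec:metric} are essentially Macbeath regions, and hierarchies of those have been used for approximate polytope membership~\cite{AFM,AM}. Separating the cells that contain a vertex from those that do not goes back to Chazelle's cuttings~\cite{Chazelle}, and our sampling arguments follow Clarkson and Shor~\cite{CS}. What is new in that part is the count of these neighborhoods along a curved $d$-dimensional set (Theorem~\ref{th-pack}).

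Section~\ref{sec:prelim} fixes the definitions and recalls the results we use. Section~\ref{sec:lower} gives the lower bound and Section~\ref{sec:arr} treats arrangements. Section~\ref{sec:metric} proves the packing bound, which Section~\ref{sec:vor} turns into a decomposition of Voronoi diagrams. Applications are in Section~\ref{sec:appl} and open questions in Section~\ref{sec:concl}.

\paragraph{Notations.} Dimensions and degrees are constants, and $\eps\in(0,1]$ is arbitrary but fixed. Hidden constants, and the exponent $c$, may depend on all of these. A set is {\em elementary} if it is semi-algebraic and is described by a bounded number of polynomials of bounded degree; these bounds may also depend on $\eps$. A {\em cell} is an elementary set homeomorphic to an open ball of some dimension. Logarithms are in base $2$. As usual, algorithms run on a real RAM that performs algebraic operations of constant size in constant time.

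\section{Diagrams and decompositions}\label{sec:prelim}

\subsection{Linear families of distance functions}

The Bregman divergence of a strictly convex differentiable generator $F$ is
$$D_F(x||p)=F(x)-F(p)-\langle\nabla F(p),x-p\rangle .$$
In a $k$-bag diagram, site $p_i$ has a generator $\sum_l\alpha_{il}F_l$ with $\alpha_{il}\ge0$. Its distance function is therefore an affine function of the vector $(x,F_1(x),\ldots,F_k(x))$. This is the only feature we need.

Fix a continuous semi-algebraic map $\varphi:[0,1]^d\to\R^L$, defined over $\mathbb{Q}$. A {\em linear family} is a set of functions
$$f_i(x)=c_{i0}+\langle c_i,\varphi(x)\rangle,\qquad i=1,\ldots,n,$$
which we identify with the sites. For example, polynomials of bounded degree form a linear family. The family has {\em precision} $B$ if its coefficients are rationals whose numerators and denominators have at most $B$ bits. It is in {\em general position} if no $d+2$ of the functions take a common value at a point of the cube.

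\subsection{Vertical decomposition}

The vertical decomposition of a set of surfaces in $\R^d$ is built in rounds~\cite{CEGS,Koltun}. The first round cuts the complement of the surfaces into maximal segments parallel to the $x_d$-axis. It groups the segments according to the sheets that contain their lower and upper endpoints, called the {\em floor} and the {\em ceiling}. Each group is projected to $\R^{d-1}$. The projection is again bounded by algebraic surfaces, and the second round treats it in the same way in direction $x_{d-1}$, and so on. Lifting back gives the final cells, called {\em prisms}.

Two consequences of the definition will be used. First, two points of the same prism have the same floor and the same ceiling in every round. Second, the construction commutes with invertible lower triangular affine maps, up to exchanging floors and ceilings.

\subsection{Three known results}

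An elementary set $Y\subset\R^L$ of dimension at most $d$ can be split into $O(1)$ smooth elementary {\em strata}, each a graph over an open subset of a coordinate subspace. Given affine functions on $\R^L$, call a point of a $d$-dimensional stratum a {\em vertex} if exactly $d+1$ of the functions attain the minimum there, and their $d$ differences have independent differentials along the stratum.

\begin{property}[Lower envelopes~\cite{HS,Sharir}]\label{pr-env}
Any $n$ affine functions have $O(n^{d+\eps})$ vertices on $Y$.
\end{property}

This is the bound for $d$-variate algebraic functions, applied on each stratum. Vertices in our sense persist under perturbation, so no general position assumption is needed.

\begin{property}[Polynomial partitions~\cite{Guth}]\label{pr-guth}
Given $n$ algebraic hypersurfaces of bounded degree in $\R^d$ and $D\ge1$, there is a nonzero polynomial $P$ of degree at most $D$ such that each of the $O(D^d)$ components of $\{P\ne0\}$ meets $O(n/D)$ of the hypersurfaces. The constants do not depend on $D$.
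\end{property}

\begin{property}[Cylindrical decomposition~\cite{BPR}]\label{pr-cad}
Given $t$ elementary sets, $\R^d$ can be partitioned, in time $t^{O(1)}$, into $t^{O(1)}$ cells, each contained in or disjoint from each of the sets.
\end{property}

\section{Vertical decompositions can be large}\label{sec:lower}

\subsection{Two cascades}

Let $d\ge4$ and $h=d-2$. Write $y_j=x_{d+1-j}$ for $j=1,\ldots,h$, so that round $j$ works in direction $y_j$. The floors will be selected by $x_1$ and the ceilings by $x_2$. Each round will multiply the number of choices on both sides by $m$.

For $a=1,\ldots,m$, let
$$q_a(t)=1-(2mt-2a+1)^2,\qquad I_a=\Big(\frac{a-1}{m},\frac am\Big),\qquad w(t)=\max_a q_a(t).$$
On $I_a$, the function $q_a$ is positive and all the others are negative. Hence $w$ maps each $I_a$ onto $(0,1]$. We write $w^j$ for the $j$-th iterate of $w$.

Put $M=8m^2$, so that $q_a'(t)<M$ for all $t\ge0$. Define affine functions by
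$$u_0=x_1,\quad u_j=y_j+Mu_{j-1},\qquad\quad v_0=x_2,\quad v_j=3-y_j+Mv_{j-1},$$
and, for $1\le j\le h$ and $1\le a\le m$, quadratic polynomials
$$G_{j,a}=u_j-q_a(u_{j-1}),\qquad H_{j,a}=v_j-q_a(v_{j-1}).$$
Let $\Sigma_m$ be the set of their $2hm$ zero sets.

\begin{lemma}\label{lem-cascade}
The vertical decomposition of $\Sigma_m$ has at least $m^{2h}$ prisms in the region where all the polynomials are positive. For each $m$, this remains true after any sufficiently small perturbation of the coefficients, and after adding any surfaces that miss a certain fixed ball.
\end{lemma}

\begin{proof}
Fix $(a_1,\ldots,a_h)$ and $(b_1,\ldots,b_h)$ in $\{1,\ldots,m\}^h$. Taking preimages under $w$, choose $x_1,x_2$ with $w^{j-1}(x_1)\in I_{a_j}$ and $w^{j-1}(x_2)\in I_{b_j}$ for all $j$. Set
$$\ell_j=w^j(x_1)-Mw^{j-1}(x_1)\le1,\qquad r_j=3-w^j(x_2)+Mw^{j-1}(x_2)\ge2,$$
and consider the box $Q=\prod_j[\ell_j,r_j]$ in the fiber above $(x_1,x_2)$.

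By induction on $j$, we have $u_j\ge w^j(x_1)>0$ on $Q$, with equality on the face $y_1=\ell_1,\ldots,y_j=\ell_j$. Moreover $\partial G_{j,a}/\partial y_j=1$, and for $i<j$,
$$\frac{\partial G_{j,a}}{\partial y_i}=\big(M-q_a'(u_{j-1})\big)M^{j-1-i}>0\quad\mbox{on }Q .$$
The polynomial $G_{j,a}$ does not depend on $y_{j+1},\ldots,y_h$. Its minimum on $Q$ is therefore $w^j(x_1)-q_a(w^{j-1}(x_1))$. This proves the following.
\begin{enumerate}
\item[(a)] On $Q$, the polynomial $G_{j,a_j}$ has positive derivatives in $y_1,\ldots,y_j$, and it vanishes on the face $y_1=\ell_1,\ldots,y_j=\ell_j$.
\item[(b)] For $a\ne a_j$, the polynomial $G_{j,a}$ is positive on all of $Q$.
\end{enumerate}
The symmetric statements hold for the $H_{j,b}$, with negative derivatives and the opposite faces. In particular, no surface meets the interior of $Q$.

Take a point in the interior of $Q$. We claim that its floor in round $j$ is the projection of
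\begin{equation}\label{eq-floor}
G_{1,a_1}=\cdots=G_{j,a_j}=0,
\end{equation}
that is $y_j=\ell_j$, and that its ceiling is the projection of $H_{1,b_1}=\cdots=H_{j,b_j}=0$.

Assume this for the earlier rounds. Round $j$ then moves the open box $\prod_{i<j}(\ell_i,r_i)$ in direction $y_j$, keeping $y_{j+1},\ldots,y_h$ fixed, until a surface enters it. (For $j=1$ the box is a point.) Nothing enters while $\ell_j<y_j<r_j$. When $y_j$ passes below $\ell_j$, the surface $G_{j,a_j}=0$ enters at the lowest corner, by (a). No other surface does. Indeed, the selected polynomials of index less than $j$ are those that define the sides of the box, and all the remaining polynomials are positive on its closure. The argument for the ceiling is the same, and the claim follows.

Two different pairs of sequences give a different floor or ceiling in the first round where they differ. So we have found $m^{2h}$ prisms.

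Now perturb the coefficients. The Jacobian of (\ref{eq-floor}) with respect to $y_1,\ldots,y_j$ is triangular with unit diagonal. By the implicit function theorem, the perturbed system defines a floor $y_j=\ell_j(y_{j+1},\ldots,y_h)$, which is $C^1$-close to the constant $\ell_j$. The same holds for the ceilings. Use the coordinates $t_j=(y_j-\ell_j)/(r_j-\ell_j)$. The curved box between these floors and ceilings becomes $[0,1]^h$, and $G_{j,a_j}$ vanishes on the face $t_1=\cdots=t_j=0$ by construction. The strict inequalities in (a) and (b) persist, so the argument applies again. Finally, it involves only small neighborhoods of finitely many boxes, and these lie in a fixed ball.
\end{proof}

\subsection{The choice of coordinates does not help}

\begin{theorem}\label{th-lower}
For every $d\ge4$ and every large $n$, there are $n$ quadrics in $\R^d$ whose vertical decomposition has $\Omega(n^{2d-4})$ prisms in every affine coordinate system. The quadrics can be taken in general position.
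\end{theorem}

\begin{proof}
Let $T=\mathrm{diag}(\lambda,\lambda^2,\ldots,\lambda^d)$. If $U$ is upper triangular with unit diagonal and entries in $[-1,1]$, then $T^{-1}UT$ has entries $U_{ij}\lambda^{j-i}$. It tends to the identity as $\lambda\to0$, uniformly in $U$. Fix $\lambda>0$ so small that all these maps are perturbations allowed by Lemma~\ref{lem-cascade}, with room to spare.

For each of the $d!$ permutation matrices $P$, take a translate of $PT\Sigma_m$. Each defining polynomial is an affine function plus the square of a nonconstant affine function. So if we move the copies far apart in generic directions, the surfaces of each copy miss the balls that Lemma~\ref{lem-cascade} attaches to the other copies. We take $m=\lfloor n/(2h\,d!)\rfloor$, and complete the set with distant spheres.

Consider any coordinate system, with linear part $A$. Gaussian elimination with column pivoting gives a permutation $P$ with $AP=A'U$, where $A'$ is invertible lower triangular and $U$ is as above. Then
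$$APT=(A'T)\,(T^{-1}UT).$$
Up to the lower triangular map $A'T$, the copy indexed by $P$ is thus a small perturbation of $\Sigma_m$. It contributes $m^{2d-4}$ prisms. The room left in the choice of $\lambda$ lets us perturb all the quadrics into general position.
\end{proof}

Together with Koltun's upper bound, this determines the exponent for all $d\ge4$. Already in $\R^5$, an arrangement of size $O(n^5)$ may have $\Omega(n^6)$ prisms.

\subsection{A Bregman Voronoi region}

\begin{theorem}\label{th-aniso}
For every $d\ge4$, there is a $(2d-3)$-bag Bregman Voronoi diagram of $n$ sites in $\R^d$, with quadratic generators, in which the vertical decomposition of a single region has $\Omega(n^{2d-4})$ prisms.
\end{theorem}

\begin{proof}
Choose a point $p_0$ at which all the polynomials of $\Sigma_m$ are positive, and let $f_0(x)=\|x-p_0\|^2$. Let $G$ be one of these polynomials. It is convex, so
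$$\mu(\lambda)=\min_x\,(f_0+\lambda G)\ \ge\ \lambda G(p_0)-\lambda^2\|\nabla G(p_0)\|^2/4 .$$
Thus the continuous function $\mu$ is positive for small $\lambda>0$. It is negative for large $\lambda$, because $G$ takes negative values. Choose $\lambda_G>0$ with $\mu(\lambda_G)=0$.

Then $f_G=f_0+\lambda_GG$ is a strictly convex quadratic function with minimum $0$, attained at some point $p_G$. Hence $f_G=D_F(\cdot||p_G)$, where $F=\|x\|^2+4m^2\lambda_Gu^2$ and $u$ is one of $u_0,\ldots,u_{h-1},v_0,\ldots,v_{h-1}$. For a large number $Z$, all these generators are convex combinations of $\|x\|^2$ and of the $2h$ functions $\|x\|^2+Zu^2$. The region of $p_0$ is the set where all the polynomials are nonnegative, and Lemma~\ref{lem-cascade} applies.
\end{proof}

\section{Small decompositions of arrangements}\label{sec:arr}

The two cascades of Section~\ref{sec:lower} interact only because every round extends its segments as far as possible. Cuts that do not come from the input can separate them. The following proof builds the hierarchical partition of~\cite{AAEZ}, and then simplifies its leaves.

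\begin{theorem}\label{th-arr}
Given $n$ elementary sets, $\R^d$ can be partitioned into $O(n^{d+\eps})$ cells, each contained in or disjoint from each of the sets.
\end{theorem}

\begin{proof}
We first show, by induction on $d$, that there is such a partition into $O(n^{d+\eps})$ {\em parts}, each an intersection of $O(\log n)$ elementary sets. The case $d=0$ is trivial.

The boundary of each input set lies in a hypersurface of bounded degree. Apply Property~\ref{pr-guth} with a large constant $D$. Each component of $\{P\ne0\}$ is elementary, and it is contained in or disjoint from all but $O(n/D)$ of the sets. Recurse on the remaining sets, and intersect the resulting parts with the component.

The set $\{P=0\}$ splits into a bounded number of elementary pieces, on each of which some coordinate projection to $\R^{d-1}$ is injective. For each piece, project the traces of the $n$ sets, apply the result in dimension $d-1$, and pull back. The number of parts satisfies
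$$T(n)\le C D^d\,T(Cn/D)+C_D\,n^{d-1+\eps},$$
where $C$ does not depend on $D$. For $D$ large enough, this gives $T(n)=O(n^{d+\eps})$. The depth of the recursion is $O(\log n)$.

Now apply Property~\ref{pr-cad} to the $O(\log n)$ sets that define a part. It cuts the part into $(\log n)^{O(1)}$ cells, and this factor is absorbed in $n^\eps$.
\end{proof}

Applied to the graphs of $n$ distance functions, the theorem decomposes their Voronoi diagram into $O(n^{d+1+\eps})$ cells. The next two sections remove the extra factor $n$.

\section{Geometry below the lower envelope}\label{sec:metric}

\subsection{Slacks, distances and boxes}

Let $S$ be a finite set of affine functions on $\R^L$. The {\em slack} of $f\in S$ at a point $p=(y,z)\in\R^{L+1}$ is $s_f(p)=f(y)-z$. Let $U(S)$ be the set of points where all slacks are positive. On $U(S)$ we use the pseudo-metric
$$\rho_S(p,q)=\max_{f\in S}\,|\log s_f(p)-\log s_f(q)| ,$$
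which is zero if $S$ is empty. A set is {\em $r$-separated} if its points are at pairwise distance at least $r$. The next two lemmas hold with constants that do not depend on the number of functions.

\begin{lemma}[Doubling]\label{lem-doubling}
For fixed $r,r'>0$, an $r'$-separated subset of a ball of radius $r$ has $O(1)$ points. Hence every $r'$-separated set contains an $r$-separated subset of proportional size.
\end{lemma}

\begin{proof}
Let $p$ be the center of the ball. The vectors $(s_f(q)/s_f(p))_{f\in S}$ lie in an affine space of dimension at most $L+1$, and their coordinates lie in $[2^{-r},2^r]$. Two points at distance at least $r'$ give vectors that differ by at least $2^{-r}(2^{r'}-1)$ in the maximum norm. A volume argument in that affine space bounds their number. The second statement follows by greedy selection.
\end{proof}

Put $\theta=1/(2L+2)$ and $\delta_0=\log(1+\theta/4)$.

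\begin{lemma}[Boxes]\label{lem-box}
For each $p\in U(S)$, there is a {\em basis} $A\subset S$ of at most $L+1$ functions such that the {\em boxes}
$$\Pi_t=\{q\ \mid\ |s_g(q)/s_g(p)-1|\le t\theta\ \ \forall g\in A\}$$
have the following properties. On $\Pi_1$, every slack is between $1/2$ and $3/2$ times its value at $p$. The box $\Pi_{1/4}$ contains the ball of radius $\delta_0$ around $p$.
\end{lemma}

\begin{proof}
Consider the linear forms $v\mapsto s_f(p+v)/s_f(p)-1$ for $f\in S$. Choose among them a basis of their span whose determinant is largest in absolute value. By Cramer's rule, every form is a combination of the chosen ones with coefficients in $[-1,1]$. This gives the first property. The second follows from the definition of $\delta_0$.
\end{proof}

A box is symmetric about $p$. It is a parallelotope, or the product of a parallelotope with a linear subspace.

\subsection{The packing bound}

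Let $Y\subset\R^L$ be a compact elementary set of dimension at most $d$, on which the functions of $S$ take values in $[0,1]$. For an integer $\Lambda\ge1$, let
$$Y(S,\Lambda)=\{(y,z)\ \mid\ y\in Y,\ z\ge-1,\ s_f(y,z)\ge2^{-\Lambda}\ \ \forall f\in S\}.$$
Let $N_d(n,\Lambda)$ be the largest size of a $1$-separated subset of $Y(S,\Lambda)$, over all $S$ with $|S|\le n$ and all $Y$ of a given description complexity. The set $Y(S,\Lambda)$ has dimension up to $d+1$, and $L$ may be much larger than $d$. The exponent below is nevertheless $d$.

\begin{theorem}\label{th-pack}
$N_d(n,\Lambda)=O(n^{d+\eps}\Lambda^c)$.
\end{theorem}

The idea is to ask what stops a point from moving freely inside $Y$. If it is stopped by functions close to the envelope, we turn it into a vertex of a shifted family and use Property~\ref{pr-env}. If it is stopped by a function that lies above many others, we move it onto a hypersurface that many points share, and use induction on $d$.

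\medskip
\begin{proof}
For $d=0$, the set $Y(S,\Lambda)$ consists of $O(1)$ vertical segments of length $O(\Lambda)$. Let $d\ge1$, and assume the theorem in dimension $d-1$, for every $\eps$ and every description complexity. Set
$$K=n^{\eps/(d+2)},\qquad \delta=\frac{\eps^2}{5(d+2)},$$
and let $c_1$ be such that $N_{d-1}(t,\Lambda+4)=O(t^{d-1+\delta}\Lambda^{c_1})$.

\paragraph{Normalization.} Take a $1$-separated subset of $Y(S,\Lambda)$, and pass to a $12$-separated subset by Lemma~\ref{lem-doubling}. Raise each point until its smallest slack is a power of two that is at most $1$. This moves it by a distance at most $1$. Keep the most frequent power $\eta$. At the cost of a factor $O(\Lambda)$, we obtain a $10$-separated set $\mathcal{P}$ in which every point has smallest slack $\eta$.

\paragraph{The neighborhood of a point.} Let $p=(y,z)\in\mathcal{P}$, and let $f_p$ be a function with slack $\eta$ at $p$. Lift each $y'\in Y$ to
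$$p[y']=(y',\,f_p(y')-\eta),\qquad\mbox{so that}\qquad s_f(p[y'])=f(y')-f_p(y')+\eta .$$
Choose numbers $\gamma_f\in(1,2)$ for $f\in S$, independent of $p$. Let $a_f=\lfloor\log s_f(p)\rfloor$. Let $W_p$ be the connected component of $y$ in the set of all $y'\in Y$ with
\begin{equation}\label{eq-W}
\gamma_f2^{a_f-3}\le s_f(p[y'])\le\gamma_f2^{a_f+3}\qquad\forall f\ne f_p .
\end{equation}
On the lift of $W_p$, every slack stays within a factor $16$ of its value at $p$, so this lift is within distance $4$ of $p$. Where an inequality of (\ref{eq-W}) is tight, the corresponding slack has changed by a factor of more than $4$.

Each tight inequality is an equation $f-f_p+\eta=\gamma_f2^b$, where $b$ is one of $O(\Lambda)$ integers. By Sard's theorem, we can choose the $\gamma_f$ so that every system of such equations, with a common $f_p$ and distinct functions $f$, is transversal on every stratum of $Y$. At most $d$ equations can then hold at one point.

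Let $J_p$ be a maximal set of these equations that hold together at some point of $W_p$. Let $Z_p$ be the component, through that point, of their solution set in $Y$. By maximality, no further inequality is tight on $Z_p\cap W_p$. This set is thus both open and closed in $Z_p$, and so $Z_p\subset W_p$. Since $\mathcal{P}$ is $10$-separated, the triple $(f_p,J_p,Z_p)$ determines $p$.

There are $O(n\,(n\Lambda)^{d-1})$ triples with $|J_p|<d$. For every other point $p$, the set $Z_p$ is a single point $y^*$. Among the $d$ functions of $J_p$, let $f^*$ have the largest slack at $p$, and call this slack $s^*$. Let $m_p(s)$ be the number of functions with slack at most $s$ at $p$. We call $p$ {\em low} if $m_p(512s^*)\le K$, and {\em high} otherwise.

\paragraph{Low points.} Fix the exponents $b_1,\ldots,b_d$ in the equations of $J_p$; there are $O(\Lambda^d)$ choices. Assign each $f\in S$ independently to each of the classes $0,\ldots,d$ with probability $1/(2(d+1)K)$, and discard it otherwise. Leave the functions of class $0$ unchanged, and replace each $f$ of class $t\ge1$ by $f+\eta-\gamma_f2^{b_t}$.

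Consider a low point $p$ with these exponents. With probability $\Omega(K^{-d-1})$, the following three things happen: $f_p$ is in class $0$, the $t$-th function of $J_p$ is in class $t$ for every $t$, and all other functions with slack at most $512s^*$ at $p$ are discarded. The $d+1$ selected functions then all equal $f_p(y^*)$ at $y^*$.

Any other surviving function $f$ has slack greater than $32s^*$ at $p[y^*]$. On the other hand, $\eta\le s^*$ and $\gamma_f2^{b_t}<2\cdot16s^*$. So the modified $f$ is strictly larger than $f_p$ at $y^*$, and $y^*$ is a vertex of the modified family. This vertex determines $p$. By Property~\ref{pr-env}, the number of low points is
\begin{equation}\label{eq-low}
O(\Lambda^dK^{d+1}n^{d+\delta}).
\end{equation}

\paragraph{High points: choosing a sample.} Let $C_1=4/\theta$. For a high point $p$, we have $m_p(512s^*)\ge1$ and $m_p\le n$. So there is an integer $0\le i\le1/\delta$ such that $\tau=512C_1^is^*$ satisfies
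$$m_p(C_1\tau)\le n^\delta m_p(\tau).$$
Note that $\tau=O(s^*)$. Group the high points by the power of two $M$ with $M/2<m_p(C_1\tau)\le M$. Then $K<M<2n$, and each point of the group $\mathcal{P}_M$ has
\begin{equation}\label{eq-many}
m_p(\tau)\ge M/(2n^\delta).
\end{equation}

Fix $M$. There is a set $R\subset S$ with the following properties.
\begin{enumerate}
\item[(i)] $|R|\le2n/M$.
\item[(ii)] At any point of $U(R)$, only $O(M\log n)$ functions of $S$ have slack at most $0$.
\item[(iii)] For at least half of the points $p\in\mathcal{P}_M$, all functions of $R$ have slack greater than $C_1\tau$ at $p$. Call these points {\em good}.
\end{enumerate}
Indeed, put each function in $R$ independently with probability $1/(4M)$. By Markov's inequality, (i) fails with probability at most $1/8$, and (iii) with probability at most $1/2$. There are $O(n^{L+1})$ sets of the form $\{f\mid s_f(q)\le0\}$, and $R$ misses one of size $t$ with probability at most $e^{-t/(4M)}$. So (ii) fails with probability at most $1/8$ if its constant is large enough.

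Take a maximal $\delta_0$-separated subset of $Y(R,\Lambda)$ for $\rho_R$. It has $O(N_d(2n/M,\Lambda))$ points. Build their boxes with respect to $R$. The boxes $\Pi_{1/4}$ cover $Y(R,\Lambda)$, which contains $\mathcal{P}$.

For one such box, with center $o$ and basis $A$, define the {\em list}
$$\cL=A\cup\{f\in S\mid s_f\le0\mbox{ somewhere on }\Pi_1\}.$$
Every function of the second set has slack at most $0$ at a vertex of a sufficiently large bounded parallelotope contained in $\Pi_1$. Since $\Pi_1\subset U(R)$, (ii) gives $|\cL|=O(M\log n)$.

If $f\notin\cL$, then $s_f$ is affine and positive on the symmetric set $\Pi_1$. On $\Pi_{1/2}$ it therefore lies between $s_f(o)/2$ and $3s_f(o)/2$. Hence:
\begin{equation}\label{eq-local}
\mbox{if }q,q'\in\Pi_{1/2}\cap U(S)\mbox{ and }\rho_S(q,q')\ge2,\mbox{ then }\rho_{\cL}(q,q')\ge2 .
\end{equation}

Let $p\in\Pi_{1/4}$ be good. Each $g\in A$ has $s_g(o)\ge s_g(p)/2>C_1\tau/2$. Raising $p$ by $\tau$ thus changes $s_g/s_g(o)$ by at most $\theta/2$, and the raised point is still in $\Pi_1$. Consequently $\cL$ contains every function with slack at most $\tau$ at $p$, and in particular $f_p$ and $f^*$.

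\paragraph{High points: crossing a wall.} Follow a path in $W_p$ from $y$ to $y^*$, and lift it. Stop early if the lift reaches the boundary of $\Pi_{1/2}$.

If we stop early, the slack of some $g\in A$ has changed by at least $\theta s_g(o)/4\ge\theta s_g(p)/8$, and $s_g(p)>\tau$. Otherwise the slack of $g=f^*$ has changed by at least $3s^*/4=\Omega(\tau)$. In both cases there is $g\in\cL$ such that $g-f_p$ changes by $\Omega(\sigma)$ along the path, where $\sigma=\max(\tau,s_g(p))$. We have $2^{-\Lambda}\le\sigma=O(1)$.

Now let $r$ be {\em any} function with slack at most $\tau$ at $p$. Since
$$g-f_p=(g-r)-(f_p-r),$$
one of $g-r$ and $f_p-r$ changes by $\Omega(\sigma)$. Both are at most $16\sigma$ in absolute value along the path, being differences of two slacks in $(0,16\sigma]$.

There is a set $\Gamma$ of $O(\Lambda)$ numbers that meets every interval arising in this way: for each power of two in the range of $\sigma$, take a grid of constant size at that scale. After a slight perturbation of $\Gamma$, each {\em wall}
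$$Y'=\{y'\in Y\mid g'(y')-r(y')=\xi\},\qquad g',r\in S,\quad \xi\in\Gamma,$$
has dimension at most $d-1$. We have shown that, for each of the $m_p(\tau)$ choices of $r$, the path meets a wall with $g',r\in\cL$. Call the lifted meeting point $p'$. It lies in $\Pi_{1/2}$ and within distance $4$ of $p$.

Fix the box and the triple $(g',r,\xi)$. The points $p'$ that come from different points $p$ are $2$-separated for $\rho_S$, and hence for $\rho_{\cL}$ by (\ref{eq-local}). They lie in $Y'(\cL,\Lambda+4)$. So there are at most $N_{d-1}(|\cL|,\Lambda+4)$ of them, with a description complexity larger by a constant.

We now count the pairs $(p,r)$ in two ways. By (iii) and (\ref{eq-many}),
$$\frac{|\mathcal{P}_M|}{2}\cdot\frac{M}{2n^\delta}
=O\Big(N_d(2n/M,\Lambda)\cdot(M\log n)^2\,\Lambda\cdot(M\log n)^{d-1+\delta}\Lambda^{c_1}\Big).$$
Therefore
\begin{equation}\label{eq-high}
|\mathcal{P}_M|=O\big(n^{3\delta}\Lambda^{c_1+1}M^d\,N_d(2n/M,\Lambda)\big).
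\end{equation}

\paragraph{Solving the recurrence.} Add (\ref{eq-low}), the $O(\log n)$ bounds (\ref{eq-high}), and the points with $|J_p|<d$. Multiply by the factor $O(\Lambda)$ lost in the normalization. Since $K^{d+1}n^\delta\le n^\eps$, we get
$$N_d(n,\Lambda)\le C\Lambda^{d+1}n^{d+\eps}+C\Lambda^{c_1+2}n^{4\delta}\max_{K<M<2n}M^dN_d(2n/M,\Lambda).$$
Suppose that $N_d(t,\Lambda)\le\alpha t^{d+\eps}$ for $1\le t<n$, and that $K>2$. As $K^\eps=n^{5\delta}$, the second term is $O(\Lambda^{c_1+2}n^{-\delta})\,\alpha n^{d+\eps}$. This is at most $\alpha n^{d+\eps}/2$ once $n$ exceeds a threshold $n_0=O(\Lambda^{(c_1+2)/\delta})$.

For $n\le n_0$, we use the crude bound $N_d(n,\Lambda)=O((n\Lambda)^{L+1})$. It holds because two points in the same face of the arrangement of the hyperplanes $s_f=2^b$, $-\Lambda\le b\le1$, are at distance less than $1$. The induction thus goes through with $\alpha=O(\Lambda^c)$.
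\end{proof}

\section{Decomposing Voronoi diagrams}\label{sec:vor}

Let $S$ be a linear family of $n$ sites with values in $[0,1]$, and let $E(x)=\min_{f\in S}f(x)$. We apply Section~\ref{sec:metric} with $Y=\varphi([0,1]^d)$. For $0<\eta\le1$, let
$$p_\eta(x)=(\varphi(x),\,E(x)-\eta)$$
be the point at depth $\eta$ under the envelope. The slack of $f$ at this point is $f(x)-E(x)+\eta\ge\eta$.

\subsection{A hierarchy of covers}

Given a {\em center} $x_0$, let $f_0$ be a nearest site of $x_0$, and let $\Pi_1$ be the box of $p_\eta(x_0)$ with respect to $S$. The {\em patch} of $x_0$ is the elementary set
$$\sigma_\eta(x_0)=\{x\in[0,1]^d\ \mid\ (\varphi(x),\,f_0(x)-\eta)\in\Pi_1\}.$$

\begin{lemma}\label{lem-patch}
If $\rho_S(p_\eta(x),p_\eta(x_0))\le\delta_0$, then $x\in\sigma_\eta(x_0)$. Conversely, let $x\in\sigma_\eta(x_0)$. Then $\rho_S(p_\eta(x),p_\eta(x_0))\le1$ and $f_0(x)\le E(x)+\eta/2$. Moreover, every nearest site $f$ of $x$ satisfies $f(x_0)\le E(x_0)+\eta$.
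\end{lemma}

\begin{proof}
Write $e=f_0(x)-E(x)\ge0$. The point $q=(\varphi(x),f_0(x)-\eta)$ is $p_\eta(x)$ raised by $e$.

If the distance is at most $\delta_0$, the slack of $f_0$ shows that $e\le\theta\eta/4$. Every slack at $q$ then differs from its value at $p_\eta(x_0)$ by a relative amount of at most $\theta/2$. So $q\in\Pi_1$.

Conversely, if $q\in\Pi_1$, the slacks at $q$ are between $1/2$ and $3/2$ times those at $p_\eta(x_0)$. A nearest site of $x$ has slack $\eta-e$ at $q$, so $e\le\eta/2$. The slacks at $p_\eta(x)$ are thus between $1/2$ and $2$ times those at $p_\eta(x_0)$. In particular, a nearest site of $x$ has slack at most $2\eta$ at $p_\eta(x_0)$.
\end{proof}

\begin{lemma}\label{lem-hier}
In time polynomial in $n$ and $\Lambda$, one can build covers of the cube by patches, one for each depth $\eta=1,1/2,\ldots,2^{-\Lambda}$, with $O(n^{d+\eps}\Lambda^c)$ patches in total. Each patch meets $O(1)$ patches of its own cover and of the next one. A patch of the last cover that contains a query point can be found in time $O(\Lambda)$.
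\end{lemma}

\begin{proof}
For each $\eta$, repeatedly choose an uncovered point as a new center, using Property~\ref{pr-cad}. By Lemma~\ref{lem-patch}, the points $p_\eta(x_0)$ of the centers are $\delta_0$-separated. Lemma~\ref{lem-doubling} and Theorem~\ref{th-pack} bound their number.

We have $\rho_S(p_\eta(x),p_{\eta/2}(x))\le1$ for all $x$. So if two patches of the same or of consecutive covers meet, the points attached to their centers are within distance $3$. Lemma~\ref{lem-doubling} gives the bound on intersections. It also shows that the first cover has $O(1)$ patches, since all slacks at depth $1$ lie in $[1,2]$.

Link each patch to the patches of the next cover that it meets. A query descends along these links, spending constant time on each cover.
\end{proof}

\subsection{The exact diagram}

\begin{theorem}\label{th-vor}
Let $S$ be a linear family of $n$ sites on $[0,1]^d$, in general position and of precision $B$. The cube can be partitioned into $O(n^{d+\eps}B^c)$ cells, on each of which the set of nearest sites is constant. The partition, together with a search structure of the same size, can be computed in expected time $O(n^{d+\eps}B^c)$. The cell and the nearest sites of any query point are then found in time $O(B)$.
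\end{theorem}

\begin{proof}
Rescale all the functions by a common factor $2^{-O(B)}$ and add a common constant, so that they take values in $[0,1]$.

Consider $d+2$ sites, and the minimum over the cube of the difference between the largest and the smallest of their values. This minimum is positive by general position. It is a fixed semi-algebraic function, defined over $\mathbb{Q}$, of the coefficients. It is therefore a root of a nonzero integer polynomial of bounded degree and of height $2^{O(B)}$, and so it is at least $2^{-O(B)}$. Hence there is $\Lambda=O(B)$ such that, at any point, at most $d+1$ sites are within $2^{-\Lambda}$ of the envelope. The same $\Lambda$ works for every subfamily.

Apply Lemma~\ref{lem-hier}. By Lemma~\ref{lem-patch}, each patch of the last cover has at most $d+1$ candidates for its nearest sites. Order these patches, and remove from each one the $O(1)$ earlier patches that it meets. Split what remains according to the set of nearest sites, and then into $O(1)$ cells. Each patch stores the $O(1)$ cells that it meets. This proves the theorem, except that the construction time is only polynomial in $n$ and $B$.

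To speed it up, fix a small $\delta>0$ and let $K=\lceil n^\delta\rceil$. A list of at most $K$ sites is handled as above, with $\delta$ in place of $\eps$. For a list of $n'>K$ sites, build the structure for a random sample of $K$ of them. Let $\sigma$ be one of its cells, let $A$ be the set of nearest sample sites on $\sigma$, and let $r\in A$. The list
$$A\ \cup\ \{f\notin A\mid f(x)\le r(x)\mbox{ for some }x\in\sigma\}$$
contains all the nearest sites of all the points of $\sigma$.

The second set contains no sample site, and such sets form a range space of bounded VC-dimension. By the $\eps$-net theorem~\cite{HW}, all the lists have size $O(n'\log K/K)$ with probability at least $1/2$. We resample until this holds. We then recurse on each list, and intersect the resulting cells with $\sigma$.

For large $n$, the lists shrink by a factor of at least $K^{1-\delta}$ at each level. So the recursion has $1/\delta+O(1)$ levels. Each final set is an intersection of a bounded number of cells, and it splits into $O(1)$ cells. Each node has $O(K^{d+\delta}\Lambda^{O(1)})$ children, and costs $n'(K\Lambda)^{O(1)}$ expected time, where the exponent of $K$ does not depend on $\delta$. The total size and time are $n^{d+O(\delta)}\Lambda^{O(1)}$. A query spends $O(\Lambda)$ time on each level. It remains to take $\delta$ small with respect to $\eps$.
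\end{proof}

The exponent $d$ cannot be lowered. Take the functions $(x_i-a/m)^2$, for $1\le i\le d$ and $0\le a\le m$, together with the constant function $(4m)^{-2}$. The region of the constant function has $m^d$ connected components. It keeps them when the constant terms are perturbed into general position, which takes $O(\log m)$ bits.

\section{Applications}\label{sec:appl}

\subsection{Nearest neighbors for $k$-bag divergences}

\begin{corollary}
Fix $k$ polynomial generators with rational coefficients on $[0,1]^d$. Consider $n$ sites in general position whose coordinates and weights have $B$ bits. Their $k$-bag Bregman Voronoi diagram can be preprocessed in expected time and space $O(n^{d+\eps}B^c)$, so that exact nearest neighbor queries take $O(B)$ time.
\end{corollary}

This is Theorem~\ref{th-vor} with $\varphi(x)=(x,F_1(x),\ldots,F_k(x))$. The leading exponent of $n$ does not depend on $k$. For general anisotropic diagrams, $k$ is of order $d^2$, so linearization gives an exponent quadratic in $d$. With $B=O(\log n)$, we obtain space $O(n^{d+\eps})$ and query time $O(\log n)$. The same bounds hold for other polynomial distance functions in general position, such as squared distances to flats and multiplicatively weighted squared distances.

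\subsection{Approximate diagrams for real data}

An additive error removes the need for both bounded precision and general position.

\begin{corollary}
Let $S$ be any linear family of $n$ sites with values in $[0,1]$, and let $0<\eta\le1/2$. The cube can be partitioned into $O(n^{d+\eps}\log^c(1/\eta))$ cells, each labelled by a site whose distance function is within $\eta$ of the minimum on the whole cell. The cell of a query point is found in time $O(\log(1/\eta))$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem-hier} with $\Lambda=\lceil\log(1/\eta)\rceil$. Label each patch of the last cover by the nearest site of its center, which is valid by Lemma~\ref{lem-patch}. Make the patches disjoint as in the proof of Theorem~\ref{th-vor}.
\end{proof}

\subsection{Cuttings}

A set {\em crosses} a cell if it meets the cell without containing it.

\begin{corollary}
Given $n$ elementary sets in $\R^d$ and $1\le r\le n$, there is a partition of $\R^d$ into $O(r^{d+\eps})$ cells, each crossed by at most $n/r$ of the sets.
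\end{corollary}

\begin{proof}
The subfamilies that cross a cell of bounded complexity form a range space of bounded VC-dimension. Apply Theorem~\ref{th-arr} to a $(1/r)$-net of size $O(r\log(2r))$ for this range space~\cite{HW}. No cell is crossed by a member of the net.
\end{proof}

The standard construction, by vertical decomposition, gives $O(r^{2d-4+\eps})$ cells.

\section{Conclusion}\label{sec:concl}

The worst-case exponent of vertical decomposition is $2d-4$ for all $d\ge4$. This cost belongs to the method and not to the problem: arrangements, and Voronoi diagrams of bounded precision, can be decomposed with exponent $d$.

Three questions remain. First, we do not know whether Theorem~\ref{th-vor} holds for arbitrary real coefficients, where our exact bound is only $O(n^{d+1+\eps})$. Second, our upper bounds are for semi-algebraic generators. They do not cover bags that mix logarithmic generators, such as those of the Kullback--Leibler and Itakura--Saito divergences. Third, the cascades of Section~\ref{sec:lower} need curved surfaces, so the size of the vertical decomposition of hyperplanes is not settled here.

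\begin{thebibliography}{99}

\bibitem{AM} A.~Abdelkader and D.~M. Mount. Economical Delone sets for approximating convex bodies. In {\em Proc. 16th Scandinavian Symposium and Workshops on Algorithm Theory (SWAT)}, 2018.

\bibitem{AAEZ} P.~K. Agarwal, B.~Aronov, E.~Ezra, and J.~Zahl. Efficient algorithm for generalized polynomial partitioning and its applications. {\em SIAM J. Comput.}, 50:760--787, 2021.

\bibitem{AAS} P.~K. Agarwal, B.~Aronov, and M.~Sharir. Computing envelopes in four dimensions with applications. {\em SIAM J. Comput.}, 26:1714--1732, 1997.

\bibitem{AES} P.~K. Agarwal, E.~Ezra, and M.~Sharir. Vertical decomposition in 3D and 4D with applications to line transversals. In {\em Proc. ACM-SIAM Symposium on Discrete Algorithms (SODA)}, 2024.

\bibitem{AS} P.~K. Agarwal and M.~Sharir. Arrangements and their applications. In {\em Handbook of Computational Geometry}, pp.~49--119. Elsevier, 2000.

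\bibitem{AZ} N.~Amenta and G.~M. Ziegler. Deformed products and maximal shadows of polytopes. {\em Contemp. Math.}, 223:57--90, 1999.

\bibitem{AFM} S.~Arya, G.~D. da~Fonseca, and D.~M. Mount. Optimal approximate polytope membership. In {\em Proc. ACM-SIAM Symposium on Discrete Algorithms (SODA)}, 2017.

\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F. Roy. {\em Algorithms in Real Algebraic Geometry}. Springer, second edition, 2006.

\bibitem{Chazelle} B.~Chazelle. Cutting hyperplanes for divide-and-conquer. {\em Discrete Comput. Geom.}, 9:145--158, 1993.

\bibitem{CEGS} B.~Chazelle, H.~Edelsbrunner, L.~J. Guibas, and M.~Sharir. A singly exponential stratification scheme for real semi-algebraic varieties and its applications. {\em Theoret. Comput. Sci.}, 84:77--105, 1991.

\bibitem{CS} K.~L. Clarkson and P.~W. Shor. Applications of random sampling in computational geometry, II. {\em Discrete Comput. Geom.}, 4:387--421, 1989.

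\bibitem{Guth} L.~Guth. Polynomial partitioning for a set of varieties. {\em Math. Proc. Cambridge Philos. Soc.}, 159:459--469, 2015.

\bibitem{HS} D.~Halperin and M.~Sharir. New bounds for lower envelopes in three dimensions, with applications to visibility in terrains. {\em Discrete Comput. Geom.}, 12:313--326, 1994.

\bibitem{HW} D.~Haussler and E.~Welzl. $\eps$-nets and simplex range queries. {\em Discrete Comput. Geom.}, 2:127--151, 1987.

\bibitem{Koltun} V.~Koltun. Almost tight upper bounds for vertical decompositions in four dimensions. {\em J. ACM}, 51:699--730, 2004.

\bibitem{LS} F.~Labelle and J.~R. Shewchuk. Anisotropic Voronoi diagrams and guaranteed-quality anisotropic mesh generation. In {\em Proc. 19th Symposium on Computational Geometry (SoCG)}, pp.~191--200, 2003.

\bibitem{NBN} F.~Nielsen, J.-D. Boissonnat, and R.~Nock. Bregman Voronoi diagrams: properties, algorithms and applications. arXiv:0709.2196, 2007.

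\bibitem{Sharir} M.~Sharir. Almost tight upper bounds for lower envelopes in higher dimensions. {\em Discrete Comput. Geom.}, 12:327--345, 1994.

\end{thebibliography}
\end{document}
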